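\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}

\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathds{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fS}{\mathfrak{S}}

\title[Derivation of the relativistic Vlasov--Poisson equation]{Derivation of the relativistic Vlasov--Poisson equation for fermion stars above the Chandrasekhar mass}
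\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the relativistic gravitational Vlasov--Poisson equation from the Schr\"odinger dynamics of $N$ pseudo-relativistic fermions. At zero temperature we also obtain the Hartree--Fock approximation in trace norm. The Newton potential is not regularized and the mass of the star is arbitrary. Above the Chandrasekhar mass the Hamiltonian is unbounded from below, and our results hold for each of its self-adjoint extensions, up to the collapse time of the limiting equation. For Slater determinant data, all extensions give the same wave function before that time, up to an error $e^{-cN}$ in norm. The proof rests on a localization in the number of fast particles.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Chandrasekhar found in 1931 that the degeneracy pressure of relativistic fermions can support a cold star only up to a critical mass \cite{Cha}. The simplest microscopic model for this effect consists of $N$ fermions with kinetic energy $\sqrt{1+p^2}$ and Newtonian attraction. Its static theory is due to Lieb and Thirring \cite{LieThi} and to Lieb and Yau \cite{LieYau}. Below the critical mass the ground state energy is given by Chandrasekhar's functional, and above it the Hamiltonian is unbounded from below.

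The motion of such a star is usually described by the relativistic Vlasov--Poisson equation or by the Hartree--Fock equation. Both predict that heavy stars can collapse in finite time, see \cite{GlaSch,LemMehRap} for the first and \cite{FroLen,HaiSch} for the second. It is natural to ask whether the many-body system follows these equations until the collapse.

For smooth interactions, the Vlasov equation was obtained from fermionic quantum dynamics by Narnhofer and Sewell \cite{NarSew} and by Spohn \cite{Spo}. Benedikter, Porta and Schlein derived the Hartree--Fock equation for regular potentials, with non-relativistic \cite{BPS1} and with relativistic dispersion \cite{BPS2}. In \cite{BPS2} they point to the Newton potential, in connection with the dynamics and collapse of fermion stars, as an important open problem. The passage from the relativistic Hartree or Hartree--Fock equation to the Vlasov equation was studied in \cite{AkiMarSpa,DieRadSch,LeoSaf}, but these works do not address the many-body evolution. With non-relativistic dispersion, the Coulomb potential was treated in \cite{PRSS} under an assumption on the Hartree--Fock solution at positive times, and in \cite{CheLeeLie,ChoLafSaf} with a cutoff or on a vanishing time scale. For boson stars, Elgart and Schlein \cite{ElgSch} covered subcritical masses, and Michelangeli and Schlein \cite{MicSch} covered supercritical masses with a regularized potential.

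We solve the problem of \cite{BPS2} for all masses. The supercritical case has a difficulty with no non-relativistic counterpart. There is no Friedrichs extension, the energy controls nothing, and a solution of the Schr\"odinger equation is only known to be square integrable. We therefore work with all weak solutions whose norm does not exceed its initial value. We prove that each of them follows the relativistic Vlasov--Poisson equation up to its collapse time, and that they are all asymptotically equal in $L^2(\R^{3N})$. The limiting initial datum is any compactly supported density allowed by the Pauli principle.

Our starting point is the localization method that Triay \cite{Tri} used for partly attractive Bose gases in three dimensions, following Nam and Napi\'orkowski \cite{NamNap} and the static arguments of \cite{LieSol,LNSS}. One studies an auxiliary evolution restricted to states with at most $M$ excitations, where the kinetic energy dominates the attraction. One then compares it with the true evolution through a cutoff spread between $M/2$ and $M$ excitations. Here the excitations are the particles whose momentum is larger than any momentum in the classical star, and $M$ is a small multiple of $N$. The comparison in \cite{Tri} uses a lower bound on the full Hamiltonian, which we do not have. Like Bo{\ss}mann, Dietze and Nam \cite{BosDieNam}, we estimate the error with the truncated state alone.

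The analysis of the truncated evolution borrows several other ideas. Trace norms of commutators are combined with the Pauli principle as in \cite{BPS1}, and the singularity is split into length scales as in \cite{PRSS}. The many-body Husimi measure and its Pauli bound appear in \cite{FouLewSol,GirRou}. Exponential weights on a coherent state transform are a tool of microlocal analysis \cite{Mar}. Our classical stability estimate is related to those of Loeper \cite{Loe} and of Lazarovici and Pickl \cite{LazPic}.

\section{Setting and main result}

\subsection{The effective equations}

Fix $\kappa>0$. We write $z=(x,p)\in\R^6$ and
\[
V(x)=-\frac{\kappa}{|x|},\qquad \langle p\rangle=\sqrt{1+|p|^2},\qquad v(p)=\frac{p}{\langle p\rangle}.
\]
For a measure $\mu$ on $\R^6$, let $\rho_\mu$ be its $x$-marginal and $\langle\mu,\varphi\rangle=\int\varphi\,\dd\mu$. The relativistic Vlasov--Poisson equation is
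\begin{equation}\label{eq:VP}
\partial_tf+b_f\cdot\nabla_zf=0,\qquad b_f=(v,F_f),\qquad F_f=-\nabla V*\rho_f .
\end{equation}
We recall its standard local theory.

\begin{prop}\label{prop:VP}
Let $f_0$ be a compactly supported probability density with $f_0\le(2\pi)^{-3}$. There is a unique maximal bounded solution $f\in C([0,T_*),L^1(\R^6))$ of \eqref{eq:VP} with $f(0)=f_0$ whose support stays bounded on compact time intervals. It is transported by a measure preserving flow which is H\"older continuous, as is its inverse. If $T_*<\infty$, the momentum support becomes unbounded as $t\to T_*$.
\end{prop}

\begin{proof}
If the momenta are bounded by $p_{\max}$, then $\rho_f\le Cp_{\max}^3$ and $|F_f|\le Cp_{\max}^2$, and $F_f$ is log-Lipschitz. These bounds are uniform under mollification of $V$ and give $\dot p_{\max}\le Cp_{\max}^2$. By compactness we obtain a solution on an interval of length $c/p_{\max}(0)$, which can be continued while $p_{\max}$ is bounded. The properties of the flow hold for every divergence free log-Lipschitz vector field. Uniqueness follows from the argument of \cite{Loe}, for which it suffices that $v$ be Lipschitz.
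\end{proof}

We call $T_*$ the collapse time. It is finite for smooth spherically symmetric data of negative energy \cite{GlaSch}, and such data exist when $\kappa$ is large.

Set $\hbar=N^{-1/3}$ and $D=-i\hbar\nabla$. The Hartree--Fock equation for an orthogonal projection $\omega$ of rank $N$ on $L^2(\R^3)$ is
\begin{equation}\label{eq:HF}
i\hbar\partial_t\omega=\big[\langle D\rangle+V*\rho-X,\omega\big],\qquad \rho(x)=\frac{\omega(x,x)}N,\qquad X(x,y)=\frac{V(x-y)\omega(x,y)}N .
\end{equation}
We use the following facts from \cite{FroLen}. For initial orbitals in $H^1$ there is a unique maximal solution, whose orbitals are continuous in $H^1$ and $C^1$ in $L^2$. It conserves the energy
\begin{equation}\label{eq:HFenergy}
\tr\langle D\rangle\omega-\frac{\kappa}{2N}\iint\frac{\omega(x,x)\omega(y,y)-|\omega(x,y)|^2}{|x-y|}\,\dd x\,\dd y ,
\end{equation}
and it exists as long as $\tr\langle D\rangle\omega$ stays bounded.

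\subsection{Main result: derivation of the relativistic Vlasov--Poisson equation}

Let $\cH^N$ be the space of antisymmetric functions in $L^2((\R^3)^N)$. The Hamiltonian of the star is
\[
H_N=\cK+\cV,\qquad \cK=\sum_{j=1}^N\langle D_j\rangle,\qquad \cV=\frac1N\sum_{i<j}V(x_i-x_j).
\]
By Hardy's inequality it is a symmetric operator on $\cD=\cH^N\cap H^1(\R^{3N})$. In physical terms $\kappa$ is proportional to the power $2/3$ of the total mass. When $\kappa$ exceeds the Chandrasekhar value, $H_N$ is unbounded from below for large $N$ \cite{LieYau}.

A \emph{weak solution} is a weakly continuous map $\Psi_N:[0,\infty)\to\cH^N$ with $\|\Psi_N(t)\|\le\|\Psi_N(0)\|=1$ and
\begin{equation}\label{eq:schro}
i\hbar\frac{\dd}{\dd t}\langle\Xi,\Psi_N(t)\rangle=\langle H_N\Xi,\Psi_N(t)\rangle\qquad\text{for all }\Xi\in\cD .
\end{equation}
Since $H_N$ commutes with complex conjugation, it has self-adjoint extensions, and each of them generates weak solutions. So do the extensions that absorb probability at the singularities. Weak limits of regularized evolutions are weak solutions as well.

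To compare $\Psi_N$ with $f$ we use coherent states. Fix a real even Schwartz function $g$ with $\|g\|_{L^2}=1$ whose Fourier transform is supported in the unit ball, and let
\[
g_z(y)=\hbar^{-3/4}g\Big(\frac{y-x}{\sqrt\hbar}\Big)e^{ip\cdot y/\hbar},\qquad (\cC u)(z)=(2\pi\hbar)^{-3/2}\langle g_z,u\rangle,\qquad \Op(\varphi)=\cC^*\varphi\,\cC .
\]
The map $\cC:L^2(\R^3)\to L^2(\R^6)$ is an isometry. For a one-body operator $0\le\gamma\le1$, the Husimi function $f_\gamma(z)=(2\pi)^{-3}\langle g_z,\gamma g_z\rangle$ satisfies
\[
0\le f_\gamma\le(2\pi)^{-3},\qquad \tr\gamma\Op(\varphi)=N\langle f_\gamma,\varphi\rangle .
\]
This applies to the reduced density matrix $\gamma_N(t)=N\tr_{2\to N}|\Psi_N(t)\rangle\langle\Psi_N(t)|$.

The Husimi measure of $\Psi\in\cH^N$ is $\PP_\Psi=|\cC^{\otimes N}\Psi(Z)|^2\dd Z$, where $Z=(z_1,\dots,z_N)$. It has mass $\|\Psi\|^2$, and $\EE_\Psi$ denotes integration against it. With $\|\cdot\|_*$ the norm of $H^{-5}(\R^6)$, we set
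\[
\mu_Z=\frac1N\sum_{j=1}^N\delta_{z_j},\qquad \fp_\Psi(f,\varepsilon)=\PP_\Psi\big(\|\mu_Z-f\|_*>\varepsilon\big).
\]
Note that $\Psi\mapsto\fp_\Psi(f,\varepsilon)^{1/2}$ is a seminorm bounded by $\|\Psi\|$.

\begin{theo}[Main Theorem]\label{theo}
Let $\kappa>0$, let $f$ be as in Proposition \ref{prop:VP} and let $0<T<T_*$. There are constants $A,C,c,\alpha>0$, depending only on $\kappa$, $f_0$, $T$ and $g$, with the following properties. Let $N\ge2$, let $\Psi_N$ and $\Psi_N'$ be two weak solutions with the same initial datum, and let $t\in[0,T]$.
\begin{enumerate}
\item For all $0<\varepsilon\le1/2$,
\begin{equation}\label{eq:main}
\fp_{\Psi_N(t)}(f(t),\varepsilon)+\|\Psi_N(t)-\Psi_N'(t)\|^2+1-\|\Psi_N(t)\|^2\le C\Big(\fp_{\Psi_N(0)}(f_0,\varepsilon^A)^{1/2}+e^{-N\varepsilon^A}\Big).
\end{equation}
\item Suppose that $\Psi_N(0)$ is a Slater determinant with density matrix $\omega_0$, and that
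\[
d_N:=\|f_{\omega_0}-f_0\|_*+N^{-1/3}\le c .
\]
Then
\begin{equation}\label{eq:slater}
\|\Psi_N(t)-\Psi_N'(t)\|\le Ce^{-cN},\qquad \|f_{\gamma_N(t)}-f(t)\|_*\le Cd_N^\alpha .
\end{equation}
\item Suppose in addition that the orbitals of $\omega_0$ belong to $H^1(\R^3)$.
\begin{enumerate}
\item The solution $\omega$ of \eqref{eq:HF} with datum $\omega_0$ exists on $[0,T]$, and $\|f_{\omega(t)}-f(t)\|_*\le Cd_N^\alpha$.
\item If $f_0=(2\pi)^{-3}\one_{\Omega}$ for a bounded open set $\Omega$ with Lipschitz boundary, then
\begin{equation}\label{eq:trace}
N^{-1}\|\gamma_N(t)-\omega(t)\|_{\fS_1}\le Cd_N^\alpha .
\end{equation}
\end{enumerate}
\end{enumerate}
\end{theo}

\begin{rem}
For fixed $\varepsilon$, the right side of \eqref{eq:main} tends to zero as soon as the two-particle marginal of $\PP_{\Psi_N(0)}$ converges weakly to $f_0\otimes f_0$. This is seen by expanding $\EE\|\mu_Z-f_0\|_*^2$. Thus chaos propagates up to $T_*$, with no assumption on the energy or on semiclassical commutators of the initial state.
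\end{rem}

\begin{rem}
Case (3b) describes a star at zero temperature, and it is the only case in which we claim convergence in trace norm. The exponents $A$ and $\alpha$ are not optimized and deteriorate as $T\to T_*$. We make no statement after the collapse.
\end{rem}

\section{The localization method}

\subsection{Presentation of the method}

Choose $R\ge1$ such that $f(t)$ is supported in $\{|z|\le R\}$ for $t\le T$, and let $B=\{|z|\le R+3\}$. A \emph{test function} is a real smooth function supported in $B$. Constants $C,c>0$ may depend on $\kappa,f_0,T,g$ and change from line to line. We fix a smooth non-increasing function $\vartheta$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

The number of excitations and the associated truncation are
\[
\cN=\sum_{j=1}^NQ_j,\qquad Q=1-P=\one(|D|>R+4),\qquad \Pi=\one(\cN\le M),\qquad M=\delta N .
\]
The constant $\delta>0$ is chosen in Proposition \ref{prop:sa} so that $\Pi H_N\Pi$ is self-adjoint on $\Pi\cD$. The truncated dynamics is then
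\begin{equation}\label{eq:trunc}
\Phi_N(t)=e^{-it\Pi H_N\Pi/\hbar}\,\Pi\Psi_N(0).
\end{equation}

We follow this state through the exponential moments
\begin{equation}\label{eq:laplace}
\EE_\Phi\,e^{N\langle\mu_Z,\varphi\rangle}=\big\langle\Phi,\Op(e^\varphi)^{\otimes N}\Phi\big\rangle .
\end{equation}
The momenta of $g_z$ lie within $\sqrt\hbar\le1$ of $p$. Hence $\Op(u)=P\Op(u)P$ whenever $u$ is supported in $B$. It follows that, for a test function $\varphi$, the operator $\Op(e^\varphi)^{\otimes N}$ preserves $\cD$ and commutes with $\Pi$. The truncation therefore creates no boundary term: every solution of the truncated equation with datum in $\Pi\cD$ satisfies
\begin{equation}\label{eq:heis}
\frac{\dd}{\dd t}\EE_{\Phi(t)}e^{N\langle\mu_Z,\varphi\rangle}=\frac i\hbar\big\langle\Phi(t),[H_N,\Op(e^\varphi)^{\otimes N}]\Phi(t)\big\rangle .
\end{equation}
From this identity we will deduce that $\Phi_N(t)$ stays concentrated near $f(t)$. In particular it rarely has more than $M/4$ excitations, and this forces every weak solution to stay close to it.

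\subsection{Control of the interaction by the kinetic energy}

\begin{prop}[Self-adjointness of the truncated Hamiltonian]\label{prop:sa}
There is $\delta>0$, depending only on $\kappa$, such that $\Pi H_N\Pi$ is self-adjoint in $\Pi\cH^N$ with domain $\Pi\cD$.
\end{prop}

A bound between quadratic forms would not suffice here, because we need to use the truncated state as a test vector in \eqref{eq:schro}.

\begin{proof}
We use the Hardy inequalities for $n$ fermions,
\begin{equation}\label{eq:hardy}
\sum_{i<j}|x_i-x_j|^{-s}\le Cn^{1-s/3}\sum_{j=1}^n|\nabla_j|^s\quad\text{on }\cH^n,\qquad s\in\{1,2\},
\end{equation}
with $C$ independent of $n$. See \cite{LieThi,LieYau} for $s=1$ and \cite{FHLS} for both cases. For a set $S$ of indices let $U_S=\sum_{i<j\in S}|x_i-x_j|^{-1}$ and $K_S=\sum_{j\in S}|\nabla_j|$. We claim that
\begin{equation}\label{eq:hardy2}
\|U_Su\|\le C|S|^{2/3}\|K_Su\|
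\end{equation}
if $u\in H^1$ is antisymmetric in the variables of $S$.

Let $n=|S|$ and expand $U_S^2$ as a sum over two pairs. By \eqref{eq:hardy} with $s=2$, the terms in which the pairs intersect are bounded by
\[
\sum_i\Big(\sum_{j\ne i}|x_i-x_j|^{-1}\Big)^2\le2n\sum_{i<j}|x_i-x_j|^{-2}\le Cn^{4/3}K_S^2 .
\]
Disjoint pairs occur only if $n\ge4$. There are at most $n^4$ such terms, all with the same expectation. Split $S$ into sets $S_1,S_2$ whose sizes differ by at most one. The product $U_{S_1}U_{S_2}$ consists of at least $cn^4$ of these terms. Applying \eqref{eq:hardy} with $s=1$ in each group of variables gives
\[
U_{S_1}U_{S_2}\le Cn^{4/3}K_{S_1}K_{S_2}\le Cn^{4/3}K_S^2 .
\]
This proves \eqref{eq:hardy2}.

By the usual Hardy inequality, $V(x_i-x_j)(1-Q_iQ_j)$ is bounded. So $\cV$ differs by a bounded operator from $\cV'=N^{-1}\sum_{i<j}Q_iQ_jV(x_i-x_j)Q_iQ_j$. Write $\Phi\in\Pi\cD$ as $\sum_{|S|\le M}\Phi_S$, where $\Phi_S=\prod_{j\in S}Q_j\prod_{j\notin S}P_j\Phi$. Each $\Phi_S$ is antisymmetric in the variables of $S$, and $\cV'\Phi_S=-\kappa N^{-1}(\prod_{j\in S}Q_j)U_S\Phi_S$. Hence
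\[
\|\cV'\Phi_S\|\le C\kappa N^{-1}M^{2/3}\hbar^{-1}\|\cK\Phi_S\|=C\kappa\delta^{2/3}\|\cK\Phi_S\|
\]
with a universal constant $C$. Both $\cV'$ and $\cK$ commute with every $Q_j$, so we may sum the squares over $S$. For small $\delta$ we get $\|\cV'\Phi\|\le\frac12\|\cK\Phi\|$, and the Kato--Rellich theorem applies.
\end{proof}

\subsection{Estimate on the truncated dynamics}

\begin{prop}[Concentration for the truncated dynamics]\label{prop:conc}
There are $\varepsilon_0>0$ and $A_0\ge1$ such that, for $0<\varepsilon\le\varepsilon_0$, $N\ge\varepsilon^{-A_0}$ and $t\in[0,T]$,
\[
\fp_{\Phi_N(t)}(f(t),\varepsilon)^{1/2}\le\fp_{\Phi_N(0)}(f_0,\varepsilon^{A_0})^{1/2}+Ce^{-N\varepsilon^{A_0}} .
\]
\end{prop}

We state three lemmas, deduce the proposition from them, and prove them afterwards. For $0<\sigma\le1$ let
\[
V_\sigma(x)=V(x)\big(1-\vartheta(|x|/\sigma-1)\big),\qquad F^\sigma_\mu=-\nabla V_\sigma*\rho_\mu,\qquad b_\mu^\sigma=(v,F_\mu^\sigma).
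\]
The potential $V_\sigma$ vanishes for $|x|\le\sigma$, equals $V$ for $|x|\ge2\sigma$, and satisfies $|\nabla^kV_\sigma|\le C_k(\sigma+|x|)^{-1-k}$.

\begin{lem}\label{lem:comm}
Let $\hbar\le\sigma\le1$, let $\varphi$ be a test function with $\|\varphi\|_{C^7}\le1$, and let $\Phi\in\cD$. Then, with $\mu=\mu_Z$,
\begin{multline*}
\Big|\frac i\hbar\big\langle\Phi,[H_N,\Op(e^\varphi)^{\otimes N}]\Phi\big\rangle-N\,\EE_\Phi\Big[\langle\mu,b^\sigma_\mu\cdot\nabla\varphi\rangle e^{N\langle\mu,\varphi\rangle}\Big]\Big|\\
\le CN\big(\sigma+\sqrt\hbar\,\sigma^{-3}\big)\|\varphi\|_{C^7}\,\EE_\Phi e^{N\langle\mu,\varphi\rangle}.
\end{multline*}
\end{lem}

Partition $\R^6$ into a grid of cubes of side $\sigma$. We call a probability measure \emph{$\sigma$-regular} if it gives mass at most $2\sigma^6$ to each cube that meets $B$.

\begin{lem}\label{lem:husimi}
Let $\Phi\in\cH^N$ with $\|\Phi\|\le1$.
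\begin{enumerate}
\item We have $\PP_\Phi(\mu_Z\text{ is not $\sigma$-regular})\le C\sigma^{-6}e^{-N\sigma^6}$.
\item For a permutation invariant Borel set $G\subset\R^{6N}$, let $\Phi_G=(\cC^*)^{\otimes N}\one_G\,\cC^{\otimes N}\Phi\in\cH^N$. Then $\|\Phi_G\|\le1$ and $\|\Phi-\Phi_G\|^2\le\PP_\Phi(G^c)$. For every real $\varphi$ with $\|\varphi\|_\infty\le1$,
\[
\EE_{\Phi_G}e^{N\langle\mu_Z,\varphi\rangle}\le e^{CN\|\varphi\|_\infty^2}\sup_{Z\in G}e^{N\langle\mu_Z,\varphi\rangle}.
\]
\end{enumerate}
\end{lem}

The last lemma is purely classical. Let $j_\eta\ge0$ be a standard even mollifier on $\R^6$, supported in $\{|z|\le\eta\}$. For $\Lambda\ge1$ and $t_0\in[0,T]$, let $I=[t_0,t_0+1/\Lambda]\cap[0,T]$ and
\[
\chi(z)=\vartheta(|z|-R-2),\qquad \chi_t(z)=\vartheta\big(|z|-R-\Lambda(t-t_0)\big),\qquad t\in I .
\]
Both functions equal $1$ on the support of $f(t)$, and $\chi_t$ vanishes for $|z|\ge R+2$. For a probability measure $\mu$ define
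\begin{gather*}
\psi_{t,\mu}=(1-\Delta_z)^{-1}j_\eta*(\chi\mu-f(t)),\qquad n_t(\mu)=\langle\mu,1-\chi_t\rangle,\\
\cE_t(\mu)=\|\psi_{t,\mu}\|_{H^1}^2+\eta^{-6}n_t(\mu)+\eta^2 .
\end{gather*}
To a real $\psi\in H^1(\R^6)$ we associate the test function $\varphi_\psi=\chi\,(j_\eta*\psi)$. Since $\|j_\eta\|_{L^2}=C\eta^{-3}$, we have
\begin{equation}\label{eq:psi}
\langle\mu-f(t),\varphi_\psi\rangle=\langle\psi_{t,\mu},\psi\rangle_{H^1},\qquad \|\psi_{t,\mu}\|_{H^1}\le C\eta^{-3},\qquad \|j_\eta*\psi\|_{C^k}\le C_k\eta^{-2-k}\|\psi\|_{H^1}
\end{equation}
for $k\ge1$. If $\mu$ were transported by $b^\sigma_\mu$, the time derivatives of $\langle\mu-f(t),\varphi_\psi\rangle$ and of $n_t(\mu)$ would be
\[
\ell_{t,\mu}(\psi)=\langle\mu,b_\mu^\sigma\cdot\nabla\varphi_\psi\rangle-\langle f(t),b_{f(t)}\cdot\nabla\varphi_\psi\rangle,\qquad k_t(\mu)=-\langle\mu,\partial_t\chi_t+b^\sigma_\mu\cdot\nabla\chi_t\rangle .
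\]

\begin{lem}\label{lem:stab}
There is a constant $\Lambda\ge1$ such that the following holds for $0<\sigma\le\eta\le1/3$ and $t\in I$, with $L=\log(1/\eta)$. Every probability measure $\mu$ satisfies
\begin{equation}\label{eq:equiv}
c\|\mu-f(t)\|_*^2\le\cE_t(\mu)\le\eta^2+C\eta^{-8}\|\mu-f(t)\|_* .
\end{equation}
If $\mu$ is $\sigma$-regular, then $|\ell_{t,\mu}(\psi)|\le C\eta^{-3}\|\psi\|_{H^1}$ and
\begin{equation}\label{eq:lyap}
2\ell_{t,\mu}(\psi_{t,\mu})+\eta^{-6}k_t(\mu)\le\Lambda L\,\cE_t(\mu).
\end{equation}
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:conc}]
We first show that, for $\eta$ small enough, $N\ge\eta^{-360}$ and $t\in I$,
\begin{equation}\label{eq:step}
\fp_{\Phi_N(t)}(f(t),\eta^{1/3})^{1/2}\le\fp_{\Phi_N(t_0)}(f(t_0),\eta^{10})^{1/2}+e^{-N\eta^{102}} .
\end{equation}
Choose
\[
\sigma=\eta^{15},\qquad \lambda(t)=\eta^{100}e^{-\Lambda L(t-t_0)}\in[\eta^{101},\eta^{100}].
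\]
The condition on $N$ means that $\sqrt\hbar\le\sigma^4$.

Lemma \ref{lem:comm} applies to exponentials of affine functions of $\mu$, so we approximate $e^{N\lambda\cE_t}$ by a finite sum of those. Let $\nu$ be a signed measure on $B$ of total variation at most $2$. Move its mass to the nearest points of a grid of mesh $h=\eta^{10}$, and round the masses to multiples of $h^7$. Since $H^5(\R^6)\subset W^{1,\infty}$, this changes $\nu$ by $O(h)$ in the norm $\|\cdot\|_*$. It thus changes $(1-\Delta)^{-1}j_\eta*\nu$ by $O(\eta^{-4}h)$ in $H^1$. There are at most $(Ch^{-7})^{Ch^{-6}}$ outcomes. We obtain a set $\cA\subset H^1$, whose elements have norm at most $C\eta^{-3}$, such that
\[
\log|\cA|\le\eta^{-70},\qquad \min_{\psi\in\cA}\|\psi-\psi_{t,\mu}\|_{H^1}\le\eta^5\quad\text{for all }t,\mu .
\]
For $\psi\in\cA$ let
\[
\cE^\psi_t(\mu)=\cE_t(\mu)-\|\psi-\psi_{t,\mu}\|_{H^1}^2=2\langle\mu-f(t),\varphi_\psi\rangle-\|\psi\|_{H^1}^2+\eta^{-6}n_t(\mu)+\eta^2 .
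\]
This is an affine function of $\mu$. Its linear part is given by the test function $2\varphi_\psi-\eta^{-6}\chi_t$, whose $C^7$ norm is at most $C\eta^{-13}$. The weight $w_t=\sum_{\psi\in\cA}e^{N\lambda\cE_t^\psi}$ satisfies
\begin{equation}\label{eq:w}
e^{N\lambda(\cE_t-\eta^{10})}\le w_t\le|\cA|\,e^{CN\eta^{94}} .
\end{equation}

Let $\Phi(t)$ solve the truncated equation with $\Phi(t_0)\in\Pi\cD$ of norm at most one, and let $y(t)=\EE_{\Phi(t)}w_t(\mu_Z)$. By \eqref{eq:heis} and Lemma \ref{lem:comm},
\[
y'\le N\lambda\,\EE_{\Phi(t)}\sum_{\psi\in\cA}\Gamma_\psi e^{N\lambda\cE_t^\psi}+CN\lambda\eta^2y,\qquad \Gamma_\psi=2\ell_{t,\mu}(\psi)+\eta^{-6}k_t(\mu)-\Lambda L\cE^\psi_t(\mu),
\]
where $\mu=\mu_Z$. Suppose first that $\mu$ is $\sigma$-regular, and put $s=\|\psi-\psi_{t,\mu}\|_{H^1}$. Lemma \ref{lem:stab} gives
\[
\Gamma_\psi\le C\eta^{-3}s+\Lambda Ls^2 .
\]
If $s\le2\eta^5$, this is at most $C\eta^2$. Otherwise it is at most $C\eta^{-7}$, and $e^{N\lambda\cE^\psi_t}\le e^{-3N\eta^{111}}w_t$ by \eqref{eq:w}. As $N\eta^{111}\ge\eta^{-249}$, the sum over $\cA$ is at most $C\eta^2w_t$.

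For arbitrary $\mu$ we have $\Gamma_\psi\le C\sigma^{-2}\eta^{-6}$. By \eqref{eq:w} and Lemma \ref{lem:husimi}, the configurations that are not $\sigma$-regular contribute to the expectation at most
\[
C\sigma^{-8}\eta^{-6}|\cA|\,e^{CN\eta^{94}-N\eta^{90}}\le\eta^2 .
\]
Thus $y'\le CN\eta^{102}(y+1)$, and
\begin{equation}\label{eq:gronwall}
y(t)\le e^{CN\eta^{102}}(y(t_0)+1).
\end{equation}
Since $w_t$ is bounded, this extends by density to all $\Phi(t_0)\in\Pi\cH^N$ of norm at most one.

We apply \eqref{eq:gronwall} to $\Phi(t_0)=\Pi(\Phi_N(t_0))_G$ with $G=\{\|\mu_Z-f(t_0)\|_*\le\eta^{10}\}$. By unitarity and Lemma \ref{lem:husimi},
\begin{equation}\label{eq:cut}
\|\Phi(t)-\Phi_N(t)\|^2\le\fp_{\Phi_N(t_0)}(f(t_0),\eta^{10}).
\end{equation}
On $G$ we have $\cE^\psi_{t_0}\le C\eta^2$ by \eqref{eq:equiv}. The projection $\Pi$ commutes with the positive operators in \eqref{eq:laplace}, so it can be dropped in an upper bound. Lemma \ref{lem:husimi} then gives
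\[
y(t_0)\le|\cA|\,e^{CN\eta^{188}+CN\eta^{102}},
\]
and therefore $y(t)\le e^{CN\eta^{102}}$. On the other hand, $\|\mu-f(t)\|_*>\eta^{1/3}$ implies $w_t(\mu)\ge\exp(cN\eta^{101+2/3})$, by \eqref{eq:equiv} and \eqref{eq:w}. For small $\eta$, Markov's inequality yields $\fp_{\Phi(t)}(f(t),\eta^{1/3})\le e^{-2N\eta^{102}}$. Together with \eqref{eq:cut} this proves \eqref{eq:step}.

With $\eta=\varepsilon^3$, the estimate \eqref{eq:step} passes from the precision $\varepsilon^{30}$ to the precision $\varepsilon$. We cut $[0,t]$ into $J=\lceil\Lambda T\rceil$ equal intervals and apply it $J$ times. This gives the proposition with $A_0=36\cdot30^J$.
\end{proof}

\subsubsection{Semiclassical approximation: proof of Lemma \ref{lem:comm}}
Fix $\beta\in C_c^\infty(\R^3)$ equal to $1$ for $|p|\le R+4$ and supported in $\{|p|\le R+5\}$.

\subsubsection*{Step 1: Smooth symbols}
For $\zeta=(k,\xi)$ let $W_\zeta=e^{i(k\cdot x+\xi\cdot D)}$. A computation of the kernel gives
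\[
\Op(e^{i\zeta\cdot z})=c_g(\sqrt\hbar\zeta)W_\zeta,\qquad c_g(k,\xi)=\int e^{-ik\cdot y}g(y-\xi/2)g(y+\xi/2)\,\dd y .
\]
The function $c_g$ is Lipschitz and bounded by one. Let $\{h,a\}=\nabla_ph\cdot\nabla_xa-\nabla_xh\cdot\nabla_pa$ and $s=\xi\cdot k'-k\cdot\xi'$. Then
\[
\frac i\hbar[W_\zeta,W_{\zeta'}]=-\frac2\hbar\sin\Big(\frac{\hbar s}2\Big)W_{\zeta+\zeta'},\qquad \{e^{i\zeta\cdot z},e^{i\zeta'\cdot z}\}=-s\,e^{i(\zeta+\zeta')\cdot z}.
\]
Suppose that $h=\int e^{i\zeta\cdot z}\dd\widehat h$ and $a=\int e^{i\zeta\cdot z}\dd\widehat a$ for finite measures $\widehat h,\widehat a$, and put $h^W=\int W_\zeta\,\dd\widehat h$. Comparing the last two formulas, we find
\begin{equation}\label{eq:smooth}
\Big\|\frac i\hbar[h^W,\Op(a)]-\Op(\{h,a\})\Big\|\le C\sqrt\hbar\int|\zeta|^2\dd|\widehat h|\int(|\zeta'|+|\zeta'|^2)\,\dd|\widehat a| .
\end{equation}
The same holds for symbols of two particles. The first integral is $O(1)$ for $h=\langle p\rangle\beta(p)$. It is $O(\sigma^{-3})$ for $h=V_\sigma(x_1-x_2)$, by scaling and because $\Delta V_\sigma\in C_c^\infty$. We also note that a test function $u$ satisfies
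\begin{equation}\label{eq:fourier}
\int\langle\zeta\rangle^3|\widehat u(\zeta)|\,\dd\zeta\le C\|u\|_{H^7}\le C\|u\|_{C^7}.
\end{equation}

\subsubsection*{Step 2: The singular part}
Let $U=V-V_\sigma$. We claim that, uniformly in $y\in\R^3$,
\begin{equation}\label{eq:sing}
\|[U(\cdot-y),h(D)]\|_{\fS_1}\le C\sigma\hbar^{-2}\|h\|_{C^3},\qquad \|[U(\cdot-y),\Op(u)]\|_{\fS_1}\le C\sigma\hbar^{-2}\|u\|_{C^7}
\end{equation}
for smooth $h$ supported in $\{|p|\le R+5\}$ and for test functions $u$.

For the first bound we may take $y=0$. Let $r$ run over the numbers $2^{-j}\sigma\ge\hbar$, $j\ge0$. Write $U=\sum_rU_r$, where $U_r=V-V_r$ for the smallest $r$ and $U_r=V_{r/2}-V_r$ otherwise. Each $U_r$ is supported in $\{|x|\le2r\}$ and satisfies
\[
\|U_r(\cdot+\hbar s)-U_r\|_{L^2}\le C\hbar r^{-1/2}\langle s\rangle,\qquad s\in\R^3 .
\]
For the smallest $r$ this follows from $\|U_r\|_{L^2}\le Cr^{1/2}$ and $r<2\hbar$. For the others it follows from $\|\nabla U_r\|_{L^2}\le Cr^{-1/2}$. The kernel of $[U_r,h(D)]$ is $(U_r(x)-U_r(x'))\hbar^{-3}\check h(s)$, with $x-x'=\hbar s$. On its support the weight $\theta(x)=\langle x/r\rangle^2$ satisfies $\theta(x)+\theta(x')\le C\langle s\rangle^2$. Therefore
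\begin{gather*}
\|[U_r,h(D)]\theta\|_{\fS_2}+\|\theta[U_r,h(D)]\|_{\fS_2}\le C(\hbar r)^{-1/2}\|h\|_{H^3},\\
\|\theta^{-1}h(D)\|_{\fS_2}=\|h(D)\theta^{-1}\|_{\fS_2}=C(r/\hbar)^{3/2}\|h\|_{L^2}.
\end{gather*}
Fix $\widetilde\beta\in C_c^\infty$ equal to $1$ for $|p|\le R+5$. It obeys the same bounds, and
\[
[U_r,h(D)]=[U_r,h(D)]\theta\cdot\theta^{-1}\widetilde\beta(D)+h(D)\theta^{-1}\cdot\theta[U_r,\widetilde\beta(D)] .
\]
This operator has trace norm at most $Cr\hbar^{-2}\|h\|_{C^3}$. Summing over $r$ gives the first bound in \eqref{eq:sing}. For the second we write
\[
\Op(u)=\Op(u)\beta(D)=\int\widehat u(\zeta)\,c_g(\sqrt\hbar\zeta)\,e^{i\hbar k\cdot\xi/2}\,e^{ik\cdot x}\,e^{i\xi\cdot D}\beta(D)\,\dd\zeta .
\]
The factor $e^{ik\cdot x}$ commutes with $U(\cdot-y)$. We apply the first bound to $h(p)=e^{i\xi\cdot p}\beta(p)$ and use \eqref{eq:fourier}.

\subsubsection*{Step 3: The Pauli principle}
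Let $\Xi,\Xi'\in L^2(\R^{3N})$ be antisymmetric in the $N-1$ variables other than $x_2$. Let $Y$ be an operator which, for each fixed $x_2=y$, acts on the variable $x_1$ as a trace class operator $Y_y$. Then
\begin{equation}\label{eq:pauli}
|\langle\Xi,Y\Xi'\rangle|\le\frac{\sup_y\|Y_y\|_{\fS_1}}{N-1}\,\|\Xi\|\,\|\Xi'\| .
\end{equation}
Indeed, on $\cH^{N-1}$ the contraction of one variable with a unit vector has norm at most $(N-1)^{-1/2}$. Apply this to the singular value decomposition of $Y_y$, and then use the Cauchy--Schwarz inequality in $y$.

\subsubsection*{Step 4: Conclusion}
Let $u=e^\varphi-1$ and $a=\Op(e^\varphi)=1+\Op(u)$. Then $\|u\|_{C^7}\le C\|\varphi\|_{C^7}$ and $e^{-1}\le a\le e$. The vector $\Xi=(a^{1/2})^{\otimes N}\Phi$ is antisymmetric, with $\|\Xi\|^2=\EE_\Phi e^{N\langle\mu,\varphi\rangle}$. By symmetry,
\[
\langle\Phi,[H_N,a^{\otimes N}]\Phi\rangle=N\big\langle\Phi,[\langle D_1\rangle,a_1]\,a_2\cdots a_N\Phi\big\rangle+\frac{N-1}2\big\langle\Phi,[V(x_1-x_2),a_1a_2]\,a_3\cdots a_N\Phi\big\rangle .
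\]
In the first term we may replace $\langle D_1\rangle$ by $\langle D_1\rangle\beta(D_1)$. In the second we write $V=V_\sigma+U$.

We apply \eqref{eq:smooth} to the kinetic term and to $V_\sigma$, with the symbols $e^\varphi$ and $e^\varphi\otimes e^\varphi$. For both symbols the second integral in \eqref{eq:smooth} is at most $C\|\varphi\|_{C^7}$, by \eqref{eq:fourier}. After multiplication by $i/\hbar$, the resulting error is at most $CN\sqrt\hbar\,\sigma^{-3}\|\varphi\|_{C^7}\|\Xi\|^2$. The Poisson brackets add up to
\[
\EE_\Phi\Big[\Big(\sum_jv(p_j)\cdot\nabla_x\varphi(z_j)-\frac1N\sum_{i\ne j}\nabla V_\sigma(x_i-x_j)\cdot\nabla_p\varphi(z_i)\Big)e^{N\langle\mu,\varphi\rangle}\Big].
\]
This is the main term of the lemma, because $\nabla V_\sigma(0)=0$.

Finally, with $U_{12}=U(x_1-x_2)$, we have $[U_{12},a_1a_2]=[U_{12},a_1]a_2+a_1[U_{12},a_2]$. The two terms give contributions of equal modulus, and the first one gives
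\[
\big\langle a_2^{-1/2}\Xi,\ a_1^{-1/2}[U_{12},a_1]a_1^{-1/2}\ a_2^{1/2}\Xi\big\rangle .
\]
By \eqref{eq:sing} and \eqref{eq:pauli} its modulus is at most $C\sigma\hbar^{-2}(N-1)^{-1}\|\varphi\|_{C^7}\|\Xi\|^2$. We multiply by $(N-1)/\hbar$ and use $\hbar^{-3}=N$. \qed

\subsubsection{Husimi measures: proof of Lemma \ref{lem:husimi}}
Let $S$ be a cube of the grid and $Y=(e-1)\Op(\one_S)$. Then $Y\ge0$ and $\tr Y=(e-1)(2\pi)^{-3}N\sigma^6\le N\sigma^6$. On antisymmetric functions, $(1+Y)^{\otimes N}\le\det(1+Y)\le e^{\tr Y}$. By \eqref{eq:laplace} we get $\EE_\Phi e^{N\mu_Z(S)}\le e^{N\sigma^6}$. Markov's inequality and a sum over the $O(\sigma^{-6})$ cubes meeting $B$ give (1).

The first two claims of (2) hold because $\cC$ is an isometry. The operator $E=e^{\varphi/2}\cC\cC^*e^{-\varphi/2}$ is idempotent. With respect to its range and the orthogonal complement, it has the form $\left(\begin{smallmatrix}1&E'\\0&0\end{smallmatrix}\right)$. Hence
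\[
\|E\|^2=1+\|E'\|^2=1+\|E-E^*\|^2\le1+C\|\varphi\|_\infty^2 .
\]
The last claim follows from
\[
\EE_{\Phi_G}e^{N\langle\mu_Z,\varphi\rangle}=\big\|E^{\otimes N}e^{N\langle\mu_Z,\varphi\rangle/2}\one_G\,\cC^{\otimes N}\Phi\big\|^2 .
\]
\qed

\subsubsection{Classical stability: proof of Lemma \ref{lem:stab}}
We write $f=f(t)$, $n=n_t(\mu)$, $\mu'=\chi\mu$, $\nu=\mu'-f$ and $\psi=\psi_{t,\mu}$. The constants $C$ below do not depend on $\Lambda$.

\subsubsection*{Step 1: Comparison of distances}
We have $\nu=\chi(\mu-f)$ and $n=\langle f-\mu,\chi_t\rangle$. Thus $\|\psi\|_{H^1}\le C\eta^{-4}\|\mu-f\|_*$ and $n\le C\|\mu-f\|_*$, while $\|\mu-f\|_*\le C$. Conversely,
\[
\|\mu-f\|_*\le\|(1-\chi)\mu\|_*+\|\nu-j_\eta*\nu\|_*+\|j_\eta*\nu\|_*\le Cn+C\eta+\|\psi\|_{H^1}.
\]
Since $n\le1$, this proves \eqref{eq:equiv}.

\subsubsection*{Step 2: Bounds on the forces}
From now on $\mu$ is $\sigma$-regular. Then $\mu(B\cap\{|x-y|\le r\})\le Cr^3$ for all $y$ and all $r\ge\sigma$. Summing over dyadic shells, we get, uniformly in $y$,
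\begin{equation}\label{eq:shell}
\int_B\frac{\dd\mu}{(\sigma+|x-y|)^2}\le C,\qquad \int_{B\cap\{|x-y|\le2\eta\}}\frac{\dd\mu}{(\sigma+|x-y|)^2}\le C\eta,\qquad \int_B\frac{\dd\mu}{(\eta+|x-y|)^3}\le CL .
\end{equation}
The bounded density $f$ satisfies the same inequalities with $\sigma=0$. It follows that
\begin{equation}\label{eq:forces}
|F^\sigma_{\mu'}|+|F^\sigma_{\chi_t\mu}|\le C,\qquad |F^\sigma_{\mu'}-F^\eta_{\mu'}|+|F_f-F^\eta_f|\le C\eta,\qquad |\nabla F^\eta_{\mu'}|+|\nabla F^\eta_f|\le CL .
\end{equation}
Nothing is assumed on $\mu$ outside $B$. However, by Fubini's theorem and the first bound in \eqref{eq:shell}, every positive measure $\widetilde\mu$ satisfies
\begin{equation}\label{eq:fubini}
\int_B|F^\sigma_{\widetilde\mu}|\,\dd\mu\le C\,\widetilde\mu(\R^6).
\end{equation}
Taking $\widetilde\mu=\mu$ and using \eqref{eq:psi} gives the stated bound on the linear form $\ell_{t,\mu}$.

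\subsubsection*{Step 3: Bound on $k_t$}
Since $|v|\le1$ and $\vartheta'\le0$,
\[
k_t(\mu)\le\int\big|\vartheta'\big(|z|-R-\Lambda(t-t_0)\big)\big|\Big(1+|F^\sigma_{\chi_t\mu}|+|F^\sigma_{(1-\chi_t)\mu}|-\Lambda\Big)\dd\mu .
\]
If $\Lambda$ is large enough, \eqref{eq:forces} and \eqref{eq:fubini} give $k_t(\mu)\le Cn$.

\subsubsection*{Step 4: Bound on $\ell_{t,\mu}(\psi)$}
Let $u=j_\eta*\psi$, so that $\|u\|_{C^1}\le C\eta^{-6}$. We have
\[
\langle\mu,b^\sigma_\mu\cdot\nabla(\chi u)\rangle=\langle\mu',b^\sigma_{\mu'}\cdot\nabla u\rangle+\langle\mu,u\,b^\sigma_{\mu'}\cdot\nabla\chi\rangle+\langle\mu,F^\sigma_{(1-\chi)\mu}\cdot\nabla_p(\chi u)\rangle .
\]
As $\mu(|z|\ge R+2)\le n$, the last two terms are $O(\eta^{-6}n)$ by \eqref{eq:forces} and \eqref{eq:fubini}. Because $\sigma\le\eta$, the function $j_\eta*(\mu'+f)$ is bounded by $C$. It is supported in $\{|z|\le R+4\}$, so
\[
\langle\mu'+f,|\nabla u|\rangle\le\int\big(j_\eta*(\mu'+f)\big)|\nabla\psi|\le C\|\psi\|_{H^1}.
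\]
Let $b=b^\eta_f$. This field is bounded and divergence free, and $|\nabla b|\le CL$. The second bound in \eqref{eq:forces} now gives
\begin{equation}\label{eq:ell}
\ell_{t,\mu}(\psi)\le\langle\nu,b\cdot\nabla u\rangle+\langle\mu',F^\eta_\nu\cdot\nabla_pu\rangle+C\eta\|\psi\|_{H^1}+C\eta^{-6}n .
\end{equation}

The first term equals $\int(j_\eta*(b\nu))\cdot\nabla\psi$. We have $|j_\eta*(b\nu)-b\,(j_\eta*\nu)|\le C\eta L\,j_\eta*|\nu|$ and $j_\eta*\nu=(1-\Delta)\psi$. An integration by parts gives
\[
\int\big((1-\Delta)\psi\big)\,b\cdot\nabla\psi=\sum_{k,l}\int\partial_k\psi\,\partial_kb_l\,\partial_l\psi .
\]
Hence the first term in \eqref{eq:ell} is at most $CL\|\psi\|_{H^1}^2+C\eta L\|\psi\|_{H^1}$.

For the second term let $O=\{x\in\R^3:|x|\le R+4\}$. Since $|\nabla F_\nu^\eta|\le CL$, this term is at most
\[
\|j_\eta*(|F^\eta_\nu|\mu')\|_{L^2}\|\psi\|_{H^1}\le C\big(\|F_\nu^\eta\|_{L^2(O)}+\eta L\big)\|\psi\|_{H^1}.
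\]
The same Lipschitz bound gives $|F^\eta_\nu-F^\eta_{j_\eta*\nu}|\le C\eta L$. Also $|F^\eta_{j_\eta*\nu}-F_{j_\eta*\nu}|\le C\eta$, because $j_\eta*\nu$ is bounded with bounded support. It remains to estimate $F_{j_\eta*\nu}$. For a vector field $\phi\in L^2(O)$, extended by zero,
\[
\Big|\int\phi\cdot F_{j_\eta*\nu}\,\dd x\Big|=\Big|\int(j_\eta*\nu)(z)\,\vartheta(|z|-R-4)\operatorname{div}(V*\phi)(x)\,\dd z\Big|\le C\|j_\eta*\nu\|_{H^{-1}}\|\phi\|_{L^2}.
\]
Here we used that $\nabla V$ is locally integrable and that convolution with $\nabla^2V$ is bounded on $L^2(\R^3)$. Thus $\|F^\eta_\nu\|_{L^2(O)}\le C(\|\psi\|_{H^1}+\eta L)$.

Altogether, $\ell_{t,\mu}(\psi)\le CL(\|\psi\|_{H^1}^2+\eta^2)+C\eta^{-6}n$. With Step 3 this proves \eqref{eq:lyap}, once $\Lambda$ is large enough. \qed

\subsection{Norm approximation}

For the comparison with a weak solution we need a smooth version of $\cN$. Let
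\[
m(p)=1-\vartheta(|p|-R-3),\qquad \widetilde\cN=\sum_{j=1}^Nm(D_j),\qquad q(\Xi)=\|\one(\widetilde\cN>M/4)\,\Xi\| .
\]
The operator $\widetilde\cN$ commutes with $\cN$ and $\cK$, and $\widetilde\cN\ge\cN$.

\begin{lem}\label{lem:compare}
Let $M\ge8$, let $\Psi_N$ be a weak solution, and let $\Phi_N$ be given by \eqref{eq:trunc}. Then
\[
1-\Re\langle\Phi_N(t),\Psi_N(t)\rangle\le q(\Psi_N(0))^2+q(\Phi_N(t))+C\int_0^tq(\Phi_N(s))\,\dd s .
\]
\end{lem}

\begin{proof}
For $\Xi,\Xi'\in\cD$ we have
\[
\langle\Xi,[\cV,\widetilde\cN]\Xi'\rangle=(N-1)\langle\Xi,[V(x_1-x_2),m(D_1)]\Xi'\rangle .
\]
Split $V=V_\sigma+U$ with $\sigma=1$. The commutator of $m(D_1)$ with the smooth part has norm at most $C\hbar\int|k||\widehat{V_\sigma}(k)|\,\dd k\le C\hbar$. For the singular part we use \eqref{eq:sing} with $h=m-1$, together with \eqref{eq:pauli}. On $\cH^N$ this gives
\[
\|[\cV,\widetilde\cN]\|\le C(N\hbar+\hbar^{-2})\le CN\hbar .
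\]

Let $\Theta=\vartheta(2\widetilde\cN/M-1)$. It is an average of the projections $\one(\widetilde\cN\le r)$ over $M/2\le r\le M$. It preserves $\cD$, and $\Theta\Pi=\Theta$. Since $\widetilde\cN\ge0$, we can write $\Theta=\int h(s)e^{is\widetilde\cN/M}\dd s$ with a fixed Schwartz function $h$. By Duhamel's formula,
\[
\|[H_N,\Theta]\|\le CM^{-1}\|[\cV,\widetilde\cN]\|\le C\hbar .
\]
Next, $V(x_i-x_j)$ commutes with $\sum_{l\ne i,j}m(D_l)$, so $\cV$ changes $\widetilde\cN$ by at most $2$. As $M/4\le M/2-2$, the commutator $[H_N,\Theta]$ vanishes on the range of $\one(\widetilde\cN\le M/4)$. Hence
\begin{equation}\label{eq:flux}
\|[H_N,\Theta]\Xi\|\le C\hbar\,q(\Xi),\qquad\Xi\in\cD .
\end{equation}

Let $\Phi(t)$ solve the truncated equation with datum in $\Pi\cD$. By Proposition \ref{prop:sa}, $\Theta\Phi(t)$ belongs to $\cD$ and is $C^1$ in $\cH^N$, with $i\hbar\partial_t\Theta\Phi=\Theta H_N\Phi$. The equation \eqref{eq:schro} therefore gives
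\[
\frac{\dd}{\dd t}\langle\Theta\Phi(t),\Psi_N(t)\rangle=-\frac i\hbar\big\langle[H_N,\Theta]\Phi(t),\Psi_N(t)\big\rangle .
\]
Using \eqref{eq:flux} and $\|\Psi_N\|\le1$, we find
\[
\big|\langle\Theta\Phi(t),\Psi_N(t)\rangle-\langle\Theta\Phi(0),\Psi_N(0)\rangle\big|\le C\int_0^tq(\Phi(s))\,\dd s .
\]
By density this holds for $\Phi=\Phi_N$. To conclude, note that $\|(1-\Theta)\Phi_N(t)\|\le q(\Phi_N(t))$ and
\[
\langle\Theta\Phi_N(0),\Psi_N(0)\rangle=\langle\Psi_N(0),\Theta\Psi_N(0)\rangle\ge1-q(\Psi_N(0))^2 .\qedhere
\]
\end{proof}

The next lemma shows that a state concentrated near $f(t)$ has few excitations.

\begin{lem}\label{lem:few}
There is $\varepsilon_1>0$ such that, for $t\in[0,T]$ and $\Xi\in\cH^N$ with $\|\Xi\|\le1$,
\[
q(\Xi)\le\fp_\Xi(f(t),\varepsilon_1)^{1/2}+e^{-\varepsilon_1^2N}.
\]
\end{lem}

\begin{proof}
Let $\phi(z)=1-\vartheta(|z|-R)$. This function vanishes on the support of $f(t)$ and equals $1$ for $|p|\ge R+1$. The operator $\Op(\one_{|p|\ge R+1})$ is a non-negative function of $D$, equal to $1$ where $|D|\ge R+2$. For $s\ge0$ it follows that
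\begin{equation}\label{eq:order}
\Op(\phi)\ge Q,\qquad \Op(e^{s\phi})\ge1+(e^s-1)\one(|D|\ge R+2)\ge e^{sm(D)} .
\end{equation}
On $G=\{\|\mu_Z-f(t)\|_*\le\varepsilon_1\}$ we have $\langle\mu_Z,\phi\rangle\le C\varepsilon_1$. We take tensor powers in \eqref{eq:order} with $s=\varepsilon_1$ and use Lemma \ref{lem:husimi}:
\[
e^{\varepsilon_1M/4}q(\Xi_G)^2\le\langle\Xi_G,e^{\varepsilon_1\widetilde\cN}\Xi_G\rangle\le\EE_{\Xi_G}e^{\varepsilon_1N\langle\mu_Z,\phi\rangle}\le e^{C\varepsilon_1^2N}.
\]
If $\varepsilon_1$ is small compared with $\delta$, this gives $q(\Xi_G)\le e^{-\varepsilon_1^2N}$. Finally, $q(\Xi)\le q(\Xi_G)+\|\Xi-\Xi_G\|$.
\end{proof}

\subsection{Proof of Theorem \ref{theo}}

\subsubsection*{Proof of 1)}
Replacing $\varepsilon$ by a fixed power of itself only changes $A$, so we may assume $\varepsilon\le\min(\varepsilon_0,\varepsilon_1)$. Take $A\ge\max(A_0,2)$ with $2^A\delta\ge8$. The estimate is trivial if $N\varepsilon^A\le1$. Assume $N\ge\varepsilon^{-A}$, which implies $M\ge8$, and set
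\[
\mathcal R=\fp_{\Psi_N(0)}(f_0,\varepsilon^A)^{1/2}+e^{-N\varepsilon^A}\le2 .
\]
Lemma \ref{lem:few} gives $\|\Psi_N(0)-\Phi_N(0)\|\le q(\Psi_N(0))\le\mathcal R$. By Proposition \ref{prop:conc} and a second use of Lemma \ref{lem:few},
\[
\fp_{\Phi_N(t)}(f(t),\varepsilon)^{1/2}+q(\Phi_N(t))\le C\mathcal R,\qquad t\in[0,T].
\]
Lemma \ref{lem:compare} now shows that $\Re\langle\Phi_N(t),\Psi_N(t)\rangle\ge1-C\mathcal R$. Both vectors have norm at most one, so
\[
\|\Psi_N(t)-\Phi_N(t)\|^2+1-\|\Psi_N(t)\|^2\le C\mathcal R .
\]
The state $\Phi_N$ depends only on the initial datum, so the same bound holds for $\Psi_N'$. The triangle inequality gives \eqref{eq:main}.

\subsubsection*{Proof of 2)}
Let $u_1,\dots,u_N$ be the orbitals of $\omega_0$. For real bounded $\varphi$, the arithmetic-geometric mean inequality gives
\[
\EE_{\Psi_N(0)}e^{N\langle\mu_Z,\varphi\rangle}=\det\big(\langle u_i,\Op(e^\varphi)u_j\rangle\big)_{i,j}\le\langle f_{\omega_0},e^\varphi\rangle^N .
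\]
By Hoeffding's lemma, $\EE_{\Psi_N(0)}e^{sN\langle\mu_Z-f_{\omega_0},\varphi\rangle}\le e^{Ns^2/2}$ for $|\varphi|\le1$ and $s\in\R$. Applied to $\cos(\zeta\cdot z)$ and $\sin(\zeta\cdot z)$, this yields
\[
\EE_{\Psi_N(0)}\exp\big(N|\langle\mu_Z-f_{\omega_0},e^{i\zeta\cdot z}\rangle|^2/8\big)\le C
\]
uniformly in $\zeta$. The measure $\langle\zeta\rangle^{-10}\dd\zeta$ that defines $\|\cdot\|_*^2$ is finite. By the inequalities of Jensen and Markov we get
\[
\fp_{\Psi_N(0)}(f_0,2r)\le\fp_{\Psi_N(0)}(f_{\omega_0},r)\le Ce^{-cNr^2},\qquad r\ge d_N .
\]
For $d_N$ small, the choice $\varepsilon=1/2$ in \eqref{eq:main} gives the first bound in \eqref{eq:slater}.

For the second take $\varepsilon=(2d_N)^{1/A}$. Since $Nd_N^2\ge1/d_N$, the right side of \eqref{eq:main} is at most $Cd_N$. As $f_{\gamma_N(t)}=\EE_{\Psi_N(t)}\mu_Z$, we obtain
\[
\|f_{\gamma_N(t)}-f(t)\|_*\le\varepsilon+C\fp_{\Psi_N(t)}(f(t),\varepsilon)+C\big(1-\|\Psi_N(t)\|^2\big)\le Cd_N^{1/A}.
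\]

\subsubsection*{Proof of 3)}
We first work on the part of $[0,T]$ where $\omega$ exists. The probability density $\mu_t=f_{\omega(t)}$ is bounded by $(2\pi)^{-3}$, so it is $\sigma$-regular for every $\sigma$. We claim that, for test functions $\varphi$ and $\hbar\le\sigma\le1$,
\begin{equation}\label{eq:HFweak}
\Big|\frac{\dd}{\dd t}\langle\mu_t,\varphi\rangle-\langle\mu_t,b^\sigma_{\mu_t}\cdot\nabla\varphi\rangle\Big|\le C\big(\sigma+\sqrt\hbar\,\sigma^{-3}\big)\|\varphi\|_{C^7}.
\end{equation}
The derivative equals
\[
\frac i{N\hbar}\tr\Big(\omega\big[\langle D\rangle\beta(D)+V_\sigma*\rho+(V-V_\sigma)*\rho-X,\Op(\varphi)\big]\Big).
\]
We treat the first two terms with \eqref{eq:smooth}. The density $\rho_{\mu_t}$ is the convolution of $\rho$ with $\hbar^{-3/2}g(\cdot/\sqrt\hbar)^2$, so replacing $-\nabla V_\sigma*\rho$ by $F^\sigma_{\mu_t}$ costs $C\sqrt\hbar\,\sigma^{-3}$. The third term is $O(\sigma\|\varphi\|_{C^7})$ by \eqref{eq:sing}. For the exchange term, Hardy's inequality gives $\|V(\cdot-y)P\|\le C/\hbar$, and hence $\|XP\|_{\fS_2}\le C(N\hbar)^{-1}\|\omega\|_{\fS_2}$. Since $\|\omega\|_{\fS_2}^2=N$, this term is $O(\hbar\|\varphi\|_\infty)$. This proves \eqref{eq:HFweak}.

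Take $\sigma=\eta^{15}$ and $N\ge\eta^{-360}$ as before. By \eqref{eq:psi}, \eqref{eq:lyap} and \eqref{eq:HFweak},
\[
\frac{\dd}{\dd t}\cE_t(\mu_t)\le\Lambda L\,\cE_t(\mu_t)+C\eta^2,\qquad t\in I .
\]
If $\|\mu_{t_0}-f(t_0)\|_*\le\eta^{10}$, then \eqref{eq:equiv} and Gr\"onwall's lemma give $\cE_t(\mu_t)\le C\eta$. For small $\eta$ this implies $\|\mu_t-f(t)\|_*\le\eta^{1/3}$ on $I$. The iteration used for Proposition \ref{prop:conc} yields
\begin{equation}\label{eq:HFrate}
\|f_{\omega(t)}-f(t)\|_*\le d_N^{1/A_0}.
\end{equation}

We now rule out blow-up on $[0,T]$. By \eqref{eq:order} and \eqref{eq:HFrate}, $\tr Q\omega\le CNd_N^{1/A_0}$. Let $\varrho_P$ and $\varrho_Q$ be the densities of $P\omega P$ and $Q\omega Q$. Then $\omega(x,x)\le2\varrho_P+2\varrho_Q$, with $\varrho_P\le CN$ and $\int\varrho_P\le N$. Daubechies' inequality \cite{Dau} states that the density of any $0\le\gamma\le1$ satisfies $\int\gamma(x,x)^{4/3}\dd x\le C\tr|\nabla|\gamma$. Combining it with the Hardy--Littlewood--Sobolev and H\"older inequalities, we get
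\[
\frac1N\iint\frac{\omega(x,x)\omega(y,y)}{|x-y|}\,\dd x\,\dd y\le CN+\frac CN\Big(\int\varrho_Q\Big)^{2/3}\int\varrho_Q^{4/3}\le CN+Cd_N^{2/(3A_0)}\tr\langle D\rangle\omega .
\]
For small $d_N$, the conserved energy \eqref{eq:HFenergy} is thus at least $\frac12\tr\langle D\rangle\omega-CN$. The kinetic energy stays bounded, so $\omega$ exists on all of $[0,T]$. This proves (a).

In case (b) we have $f(t)=(2\pi)^{-3}\one_{\Omega_t}$, where $\Omega_t$ is the image of $\Omega$ under the flow. The inverse flow is H\"older continuous and preserves measure. Hence, for $r\le1$, the $r$-neighbourhood of $\partial\Omega_t$ has measure at most $Cr^s$ for some $s>0$. Let $\gamma$ be either $\gamma_N(t)$ or $\omega(t)$. Mollifying $\one_{\Omega_t}$ at scale $r$ and using $f_\gamma\le(2\pi)^{-3}$, we find
\[
e_\gamma:=1-\int_{\Omega_t}f_\gamma=\langle f(t)-f_\gamma,\one_{\Omega_t}\rangle\le Cr^s+Cr^{-5}\|f_\gamma-f(t)\|_* .
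\]
By \eqref{eq:slater} and \eqref{eq:HFrate}, a suitable choice of $r$ gives $e_\gamma\le Cd_N^{2\alpha}$ for some $\alpha>0$.

The operator $Y=\Op(\one_{\Omega_t})$ satisfies $0\le Y\le1$, $\tr Y=N$ and $\tr\gamma Y=N(1-e_\gamma)$. Since $\tr\gamma\le N$, both $\tr\gamma(1-Y)$ and $\tr(1-\gamma)Y$ are at most $Ne_\gamma$. We write $\gamma-Y=\gamma(1-Y)-(1-\gamma)Y$ and apply the Cauchy--Schwarz inequality:
\[
\|\gamma-Y\|_{\fS_1}\le(\tr\gamma)^{1/2}\big(\tr\gamma(1-Y)\big)^{1/2}+(\tr Y)^{1/2}\big(\tr(1-\gamma)Y\big)^{1/2}\le2N\sqrt{e_\gamma}.
\]
Adding these bounds for $\gamma=\gamma_N(t)$ and $\gamma=\omega(t)$ gives \eqref{eq:trace}. \qed

\end{document}
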